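\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\eff}{eff}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vare}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}

\title[A uniform gap in the degree theorem]{A uniform gap in the degree theorem for complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
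The degree of a map between closed manifolds covered by the same rank one symmetric space is at most the ratio of their volumes. We study how close a map can come to this bound without being homotopic to a covering.

We show that for complex hyperbolic manifolds of complex dimension $n\geq 2$ there is a gap that depends only on~$n$. The same gap holds for volumes of representations into $\PU(n,1)$, and it persists if the domain is only assumed to be K\"ahler with almost constant holomorphic sectional curvature.

It follows that the real hyperbolic spaces are the only irreducible symmetric spaces of non-compact type without such a gap.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible symmetric space of non-compact type. By an \emph{$X$-manifold} we mean an oriented closed connected Riemannian manifold with universal covering~$X$. The \emph{efficiency} of a continuous map $\varphi\colon M\to N$ between $X$-manifolds is
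\[
\eff(\varphi):=|\deg\varphi|\cdot\frac{\vol(N)}{\vol(M)}.
\]
If $X$ has rank one, then the degree theorem states that $\eff(\varphi)\leq 1$ and that, in dimension at least~$3$, equality holds only for maps homotopic to Riemannian coverings. This strengthening of Mostow rigidity is due to Gromov and Thurston for real hyperbolic manifolds~\cite[Theorem~6.4]{thurston}. It follows from work of Siu and Corlette for complex hyperbolic manifolds~\cite{siu,corlette}, and Besson, Courtois, and Gallot gave a proof for all spaces of rank one~\cite{bcg}.

It is natural to ask whether the equality case is isolated, uniformly over all manifolds:

\begin{quest}\label{q:gap}
For which $X$ is there a constant $c<1$ such that every map between $X$-manifolds of efficiency greater than~$c$ is homotopic to a covering?
\end{quest}

Uniformity matters as soon as one passes to finite coverings. Derbez, Liu, Sun, and Wang showed that every closed hyperbolic $3$-manifold~$M$ has finite coverings that map to any given closed hyperbolic $3$-manifold with efficiency at least $c(M)>0$~\cite{dlsw}. One may hope for more:

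\begin{quest}\label{q:virtual}
Let $M$ and $N$ be $X$-manifolds. Do finite coverings of~$M$ admit maps to~$N$ of efficiency arbitrarily close to~$1$?
\end{quest}

For real hyperbolic spaces, a simple folding construction shows that there is no gap. In higher rank and for the quaternionic and Cayley hyperbolic spaces, superrigidity makes every map of non-zero degree homotopic to a covering. Thus Question~\ref{q:gap} is a question about complex hyperbolic spaces. There, neither argument applies: there are no totally geodesic real hypersurfaces to fold along, and there do exist surjective holomorphic maps between closed complex hyperbolic surfaces that are not coverings~\cite{mostow80,toledo,deraux}.

In this article, we settle the complex hyperbolic case of both questions, and hence Question~\ref{q:gap} in general. The precise statements follow.

\subsection{The degree gap}

The volume of a closed complex hyperbolic manifold is proportional to its Euler characteristic. So the degree theorem gives $\eff(\varphi)\leq 1-1/|\chi(M)|$ for all maps $\varphi\colon M\to N$ that are not homotopic to a covering. This bound degenerates as the volume grows, and we know of no bound in the literature that does not.

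\begin{thm}[degree gap]\label{thm:degree}
For every $n\geq 2$ there is a constant $c_n<1$ such that the following holds. If $\varphi\colon M\to N$ is a continuous map between oriented closed connected complex hyperbolic manifolds of complex dimension~$n$, then either $\varphi$ is homotopic to a Riemannian covering or
\[
|\deg\varphi|\cdot\vol(N)\leq c_n\cdot\vol(M).
\]
\end{thm}

The constant~$c_n$ comes from a compactness argument and is not explicit.

\begin{cor}\label{cor:classification}
A constant as in Question~\ref{q:gap} exists if and only if $X$ is not a real hyperbolic space.
\end{cor}

\begin{cor}\label{cor:virtual}
For complex hyperbolic manifolds of complex dimension $n\geq2$, the answer to Question~\ref{q:virtual} is affirmative only if $M$ and $N$ have a common finite Riemannian covering. Otherwise, all maps from finite coverings of~$M$ to~$N$ have efficiency at most~$c_n$.
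\end{cor}

\subsection{Volumes of representations and pinched K\"ahler manifolds}

Let $\B\subset\C^n$ be the unit ball with the complex hyperbolic metric of holomorphic sectional curvature~$-4$. Its group of holomorphic automorphisms is $\PU(n,1)$. We call a complete connected K\"ahler manifold \emph{$\vare$-pinched} if its holomorphic sectional curvatures lie in $[-4-\vare,-4+\vare]$.

Let $M$ be a closed K\"ahler manifold of complex dimension~$n$. The \emph{volume} $\vol(\rho)$ of a representation $\rho\colon\pi_1(M)\to\PU(n,1)$ is the integral over~$M$ of the pull-back of the volume form under any smooth $\rho$-equivariant map $\widetilde M\to\B$. Corlette proved that representations of maximal volume of cocompact complex hyperbolic lattices are discrete and faithful~\cite{corlette}. We show that both the maximality and the curvature assumption can be relaxed by amounts that depend only on the dimension.

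\begin{thm}[volume gap]\label{thm:rep}
For every $n\geq2$ there are $\vare_n>0$ and $c_n<1$ such that the following holds. Let $M$ be a closed $\vare_n$-pinched K\"ahler manifold of complex dimension~$n$, and let $\rho\colon\pi_1(M)\to\PU(n,1)$ satisfy
\[
|\vol(\rho)|>c_n\cdot\vol(M).
\]
Then $\rho$ is discrete and faithful, and $M$ is biholomorphic or anti-biholomorphic to $\rho(\pi_1(M))\backslash\B$.
\end{thm}

\subsection{Holomorphic maps}

The theory of harmonic maps reduces the above results to a statement on holomorphic maps, for which compactness of the domain is not needed. We write $J_f$ for the Riemannian Jacobian of a map~$f$.

\begin{thm}\label{thm:holo}
For every $n\geq2$ there are $\vare_n,\delta_n\in(0,1)$ such that the following holds. Let $M$ be an $\vare_n$-pinched K\"ahler manifold of complex dimension~$n$ and finite volume. Let $f\colon\widetilde M\to\B$ be holomorphic and equivariant with respect to a representation $\pi_1(M)\to\PU(n,1)$. If $f$ is not a biholomorphism, then
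\[
\vol\bigl(\{x\in M\mid J_f(x)\leq 1/2\}\bigr)\geq 4\delta_n\cdot\vol(M)
\]
and
\[
\int_M J_f\leq(1-\delta_n)\cdot\vol(M).
\]
\end{thm}

This fails for $n=1$, as double coverings of surfaces of large genus with two branch points show. It also contrasts with the examples of Gromov and Thurston~\cite{gt}. These are branched coverings of real hyperbolic manifolds with almost hyperbolic metrics that agree with the pulled back metric away from the branch locus. By Theorem~\ref{thm:holo}, a holomorphic branched covering of a closed complex hyperbolic manifold with an almost complex hyperbolic K\"ahler metric must contract volume on a definite proportion of its domain. Chern numbers of pinched K\"ahler manifolds were studied by Deraux and Seshadri~\cite{ds}. We do not decide whether all sufficiently pinched closed K\"ahler manifolds are ball quotients.

The proof of Theorem~\ref{thm:holo} plays a local lower bound for the square of the ramification class against the Hodge index inequality. Its closest antecedent is the work of Cao and Mok on holomorphic immersions between ball quotients~\cite{caomok}; see also Koziarz and Mok~\cite{km}. From there we take the semipositive form $\omega-f^*\omega$ and the idea of following the totally geodesic leaves of its kernel to the boundary sphere.

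\subsection*{Organization of this article}
Section~\ref{sec:forms} introduces the forms attached to a holomorphic map and recalls the Hodge index inequality. Section~\ref{sec:rankone} contains a rigidity result for self-maps of the ball. We prove Theorem~\ref{thm:holo} in Section~\ref{sec:gap} and deduce the other results in Section~\ref{sec:degrees}.

\section{The defect form and the ramification form}\label{sec:forms}

Throughout, $n\geq2$, and all K\"ahler manifolds have complex dimension~$n$. Functions are integrated with respect to the Riemannian measure.

\subsection{K\"ahler manifolds}

If the metric is $|v|^2=\sum g_{j\bar k}v_j\bar v_k$ in holomorphic coordinates, then the K\"ahler form and the Ricci form are
\[
\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k,\qquad \Ric=-\ddb\log\det(g_{j\bar k}).
\]
On the ball, we have $\omega_\B=-\ddb\log(1-|z|^2)$ and $\Ric_\B=-(n+1)\,\omega_\B$.

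We identify real $(1,1)$-forms with Hermitian forms. If $\alpha$ has the eigenvalues $a_1,\dots,a_n$ with respect to~$\omega$, we put
\[
s_1(\alpha):=\sum_j a_j,\qquad s_2(\alpha):=\sum_{j<k}a_ja_k.
\]
Then
\begin{equation}\label{eq:s2}
s_2(\alpha)\cdot\omega^n=\binom n2\cdot\alpha^2\wedge\omega^{n-2}
\qquad\text{and}\qquad
s_2(\alpha)\leq\frac12\, s_1(\alpha)^2 .
\end{equation}
If $\alpha\geq0$, then $s_2(\alpha)\geq0$, with equality if and only if $\alpha$ has rank at most one. The operator $\Delta u:=s_1(\ddb u)$ is a constant multiple of the Laplace--Beltrami operator.

\begin{rem}\label{rem:pinched}
The curvature tensor of a K\"ahler metric depends linearly on its holomorphic sectional curvatures~\cite[Chapter~IX.7]{kn}. Hence, on an $\vare$-pinched manifold, it differs from the tensor of constant holomorphic sectional curvature~$-4$ by at most $C(n)\cdot\vare$. We fix $\vare_0>0$ such that all $\vare_0$-pinched manifolds have sectional curvature in $[-5,-1/2]$. We also fix $V\geq1$ such that all balls of radius~$1$ in such manifolds have volume at most~$V$.
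\end{rem}

\subsection{Forms attached to a holomorphic map}

Let $(Y,\omega)$ be a K\"ahler manifold and let $f\colon Y\to\B$ be holomorphic. The Jacobian $J_f=(f^*\omega_\B)^n/\omega^n$ is a smooth non-negative function. We consider the closed real $(1,1)$-forms
\[
\eta_f:=\omega-f^*\omega_\B,\qquad
\theta_f:=f^*\Ric_\B-\Ric_Y,
\]
and we call $\eta_f$ the \emph{defect form} of~$f$. They are related by
\begin{equation}\label{eq:theta-eta}
\theta_f=(n+1)\,\eta_f-\bigl(\Ric_Y+(n+1)\,\omega\bigr).
\end{equation}
In coordinates, $J_f=|\det Df|^2\cdot(\det g_\B\circ f)/\det g_Y$. Therefore,
\begin{equation}\label{eq:logJ}
\theta_f=-\ddb\log J_f\qquad\text{on }\{J_f>0\}.
\end{equation}

If $f$ descends to a surjective map of closed manifolds, then $\theta_f/2\pi$ represents the class of the ramification divisor. We will use a modification of~$\theta_f$ that vanishes wherever $f$ is close to a local isometry. We fix a smooth non-increasing function $\lambda\colon[0,\infty)\to[0,1]$ that equals~$1$ on $[0,1/4]$, is positive on $[0,1/2)$, and vanishes on $[1/2,\infty)$.

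\begin{defn}[ramification form]
The \emph{ramification form} of~$f$ is
\begin{equation}\label{eq:Theta}
\Theta_f:=\lambda(J_f)\cdot\theta_f-\frac{\lambda'(J_f)}{J_f}\cdot i\,\partial J_f\wedge\bar\partial J_f ,
\end{equation}
where the second term is read as~$0$ on $\{J_f<1/4\}$.
\end{defn}

\begin{lemma}\label{lem:Theta}
The form $\Theta_f$ is a smooth closed real $(1,1)$-form. It vanishes on $\{J_f\geq1/2\}$ and satisfies $\Theta_f\geq\lambda(J_f)\cdot\theta_f$.
\end{lemma}

\begin{proof}
On $\{J_f<1/4\}$ we have $\Theta_f=\theta_f$. Let $\Lambda$ be a primitive of $\lambda(t)/t$ on $(0,\infty)$. By~\eqref{eq:logJ}, we have $\Theta_f=-\ddb\Lambda(J_f)$ on $\{J_f>0\}$. These two open sets cover~$Y$, so $\Theta_f$ is smooth and closed. The other claims hold because $\lambda$ and $\lambda'$ vanish on $[1/2,\infty)$, while $\lambda'\leq0$ and $i\,\partial J_f\wedge\bar\partial J_f\geq0$.
\end{proof}

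None of $J_f$, $\eta_f$, $\theta_f$, $\Theta_f$ changes if $f$ is followed by an automorphism of~$\B$, and all of them are natural under holomorphic isometries of~$Y$. In particular, for an equivariant map $f\colon\widetilde M\to\B$ they descend to~$M$.

\subsection{The Hodge index inequality}

For closed manifolds, the next lemma is a weak form of the Hodge index theorem. We give a proof that also covers manifolds of finite volume.

\begin{lemma}\label{lem:hodge}
Let $M$ be a complete connected K\"ahler manifold of finite volume, and let $\alpha$ be a smooth bounded closed real $(1,1)$-form on~$M$. Then
\[
\int_M s_2(\alpha)\leq\frac1{2\vol(M)}\cdot\Bigl(\int_M s_1(\alpha)\Bigr)^2 .
\]
\end{lemma}

\begin{proof}
Let $u\in C_c^\infty(M)$ be real-valued and put $\alpha_u:=\alpha-\ddb u$. As $\alpha$ and $\omega$ are closed, $(\alpha_u^2-\alpha^2)\wedge\omega^{n-2}$ is the differential of a compactly supported form. By Stokes' theorem and~\eqref{eq:s2},
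\begin{equation}\label{eq:hodge}
\int_M s_2(\alpha)=\int_M s_2(\alpha_u)\leq\frac12\int_M\bigl(s_1(\alpha)-\Delta u\bigr)^2 .
\end{equation}
An $L^2$-function orthogonal to $\Delta(C_c^\infty(M))$ is harmonic, and hence constant because $M$ is complete~\cite{yau}. So $\Delta(C_c^\infty(M))$ is dense in the space of $L^2$-functions of mean zero. Let $m$ be the mean of~$s_1(\alpha)$. If $\Delta u$ tends to $s_1(\alpha)-m$ in~$L^2$, then the right hand side of~\eqref{eq:hodge} tends to $m^2\vol(M)/2$.
\end{proof}

\section{Self-maps of the ball with defect of rank one}\label{sec:rankone}

Let $f\colon\B\to\B$ be holomorphic. The Schwarz lemma and the transitivity of $\PU(n,1)$ give $\eta_f\geq0$. Thus the kernel of~$\eta_f$ at a point consists of the tangent vectors whose length is preserved by~$df$. The goal of this section is the following result.

\begin{prop}[rank one rigidity]\label{prop:rankone}
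Let $n\geq 2$ and let $f\colon\B\to\B$ be holomorphic. If $\eta_f$ has rank at most one at every point, then $f$ is an automorphism of~$\B$.
\end{prop}

We use two classical facts. First, automorphisms of~$\B$ are linear fractional maps whose denominators have no zero on the closed ball, and they preserve the sphere~$\partial\B$~\cite[Chapter~2]{rudin}. In particular, they permute the intersections of~$\B$ with complex affine subspaces. The second fact is a theorem of Alexander.

\begin{thm}[{\cite{alexander}}]\label{thm:alexander}
Let $n\geq2$ and let $U\subset\C^n$ be an open ball centred at a point of~$\partial\B$. Every non-constant holomorphic map $G\colon U\to\C^n$ with $G(U\cap\partial\B)\subset\partial\B$ agrees on $U\cap\B$ with an automorphism of~$\B$.
\end{thm}

\subsection{Isometric directions}

The equality case of the Schwarz lemma takes the following form.

\begin{lemma}\label{lem:leaf}
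Let $f\colon\B\to\B$ be holomorphic, let $x\in\B$, and let $K_x\subset\C^n$ be the kernel of~$\eta_f$ at~$x$. Then $f$ agrees on $(x+K_x)\cap\B$ with an automorphism of~$\B$. In particular, if $\eta_f$ vanishes at one point, then $f$ is an automorphism.
\end{lemma}

\begin{proof}
Composing with automorphisms, we may assume that $x=0=f(0)$. The restriction of $Df(0)$ to~$K_0$ is a linear isometry. Composing with a unitary map, we may assume that it is the inclusion. For a unit vector $v\in K_0$, the map $\zeta\mapsto\langle f(\zeta v),v\rangle$ is a self-map of the unit disc that fixes~$0$ with derivative~$1$. So it is the identity. Since $|f(\zeta v)|\leq|\zeta|$, we get $f(\zeta v)=\zeta v$.
\end{proof}

\subsection{Setup}

For the rest of this section, we assume for a contradiction that $f$ satisfies the hypothesis of Proposition~\ref{prop:rankone} and is not an automorphism. By Lemma~\ref{lem:leaf}, the real analytic form~$\eta_f$ has rank exactly one everywhere. Hence, $K_x$ is a complex hyperplane that depends real analytically on~$x$.

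We use coordinates $(z,w)\in\C^{n-1}\times\C$ and write $b\cdot z=\sum b_jz_j$. After a unitary change of coordinates, $K_0=\{w=0\}$. For $t$ in a small disc $T\subset\C$ around~$0$, we then have
\[
K_{(0,t)}=\{(z,w)\mid w=\beta(t)\cdot z\},
\]
where $\beta\colon T\to\C^{n-1}$ is real analytic and $\beta(0)=0$. The real analytic map
\[
\Psi\colon T\times\C^{n-1}\longrightarrow\C^n,\qquad \Psi(t,z):=\bigl(z,\;t+\beta(t)\cdot z\bigr)
\]
parametrizes the affine hyperplanes $(0,t)+K_{(0,t)}$. Writing $\beta_t=\partial\beta/\partial t$ and $\beta_{\bar t}=\partial\beta/\partial\bar t$, its real Jacobian determinant is
\begin{equation}\label{eq:D}
D(t,z)=|1+\beta_t(t)\cdot z|^2-|\beta_{\bar t}(t)\cdot z|^2 .
\end{equation}

\subsection{Degeneration on the sphere}

\begin{lemma}\label{lem:degenerate}
If $\Psi(t,z)\in\partial\B$, then $D(t,z)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:leaf}, for every $t\in T$ there is an automorphism~$\phi_t$ that agrees with~$f$ on $\Psi(\{t\}\times\C^{n-1})\cap\B$. Since $\phi_t$ is linear fractional and $\Psi(t,0)\in\B$, we can write
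\[
F(t,z):=\phi_t\bigl(\Psi(t,z)\bigr)=a(t)+\frac{L(t)z}{1+c(t)\cdot z}.
\]
Here, $L(t)\colon\C^{n-1}\to\C^n$ is linear and injective, and the denominator is non-zero whenever $\Psi(t,z)$ lies in the closed ball. The coefficients satisfy
\[
a(t)=F(t,0),\qquad L(t)=D_zF(t,0),\qquad
c_j(t)\cdot\frac{\partial F}{\partial z_j}(t,0)=-\frac12\cdot\frac{\partial^2F}{\partial z_j^2}(t,0).
\]
Near $T\times\{0\}$ we have $F=f\circ\Psi$, and the vectors $\partial F/\partial z_j(t,0)$ are non-zero. So $a$, $L$, and $c$ are real analytic on~$T$. Consequently, $F$ is real analytic near every point that $\Psi$ maps into the closed ball.

Suppose that $p:=\Psi(t_0,z_0)\in\partial\B$ and $D(t_0,z_0)\neq0$. Then $\Psi$ has a real analytic local inverse near~$p$, and $G:=F\circ\Psi^{-1}$ is real analytic on a small ball~$U$ around~$p$. For $q=\Psi(t,z)\in U$ we have $G(q)=\phi_t(q)$. Therefore,
\[
G=f\ \text{ on } U\cap\B\qquad\text{and}\qquad G(U\cap\partial\B)\subset\partial\B.
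\]
The real analytic form $\bar\partial G$ vanishes on $U\cap\B$, and hence on~$U$. Moreover, $G$ is not constant, because $df$ is injective on the non-zero spaces~$K_x$. By Theorem~\ref{thm:alexander} and the identity theorem, $f$ is an automorphism, contrary to our assumption.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rankone}}

We show that no family of hyperplanes can satisfy the conclusion of Lemma~\ref{lem:degenerate}.

If $n\geq3$, then there is a unit vector $z\in\C^{n-1}$ with $\beta_{\bar t}(0)\cdot z=0$. Both points $\Psi(0,\pm z)$ lie on~$\partial\B$. But the numbers $D(0,\pm z)=|1\pm\beta_t(0)\cdot z|^2$ cannot both vanish. This contradicts Lemma~\ref{lem:degenerate}.

Now let $n=2$. For fixed $t\in T$, we compare the following functions of $z\in\C$:
\begin{align*}
D(t,z)&=1+2\Real(\beta_t z)+\bigl(|\beta_t|^2-|\beta_{\bar t}|^2\bigr)|z|^2,\\
1-|\Psi(t,z)|^2&=1-|t|^2-2\Real(\bar t\beta z)-\bigl(1+|\beta|^2\bigr)|z|^2 .
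\end{align*}
The zero set of the second function is a circle of positive radius. By Lemma~\ref{lem:degenerate}, the first function vanishes on this circle. Functions of this shape that vanish on a given circle form a one-dimensional real vector space. So the two functions are proportional, which means that
\begin{equation}\label{eq:system}
\beta_t=-\frac{\bar t\beta}{1-|t|^2},\qquad
|\beta_{\bar t}|^2=|\beta_t|^2+\frac{1+|\beta|^2}{1-|t|^2}.
\end{equation}
The first equation says that $\partial_t\bigl(\beta/(1-|t|^2)\bigr)=0$. Hence, $\beta=(1-|t|^2)\cdot\bar h$ for a holomorphic function~$h$ on~$T$ with $h(0)=0$. The second equation of~\eqref{eq:system} becomes
\begin{equation}\label{eq:h}
\bigl|(1-|t|^2)\,h'(t)-\bar t\,h(t)\bigr|^2=|h(t)|^2+\frac1{1-|t|^2}.
\end{equation}
If $h(t)=h_1t+h_2t^2+h_3t^3+\cdots$, then
\[
(1-|t|^2)\,h'(t)-\bar t\,h(t)=h_1+2h_2t+3h_3t^2-2h_1t\bar t+O(|t|^3).
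\]
Comparing the coefficients of $1$, $t$, and $t\bar t$ in~\eqref{eq:h}, we obtain
\[
|h_1|^2=1,\qquad 2h_2\bar h_1=0,\qquad 4|h_2|^2-4|h_1|^2=|h_1|^2+1 .
\]
The first two equations turn the third into $-4=2$. This contradiction proves Proposition~\ref{prop:rankone}.\qed

\section{The gap for holomorphic maps}\label{sec:gap}

\subsection{Strategy of proof of Theorem~\ref{thm:holo}}

Let $\tau$ be the proportion of~$M$ on which $J_f\leq1/2$. The ramification form is bounded and vanishes elsewhere. So the Hodge index inequality bounds the mean of $s_2(\Theta_f)$ from above by a multiple of~$\tau^2$. On the other hand, Proposition~\ref{prop:rankone} and a compactness argument show that every point with $J_f\leq1/2$ has a definite amount of $s_2(\Theta_f)$ nearby. This bounds the same mean from below by a multiple of~$\tau$. Hence, $\tau$ is zero or bounded away from zero.

\subsection{The model case}

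Let $\F$ be the set of holomorphic maps $f\colon\B\to\B$ with $f(0)=0$. By the Schwarz lemma and Montel's theorem, $\F$ is compact for the topology of smooth convergence on compact sets. We write $B(y,r)$ for the Riemannian ball of radius~$r$ around~$y$.

\begin{lemma}\label{lem:model}
There are $A\geq1$ and $\kappa\in(0,1]$ such that for all $f\in\F$:
\begin{enumerate}
\item the eigenvalues of $\Theta_f$ at~$0$ lie in $[0,A-1]$;
\item if $J_f(0)\leq1/2$, then $\int_{B(0,1)}s_2(\Theta_f)\geq2\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:theta-eta} and Lemma~\ref{lem:Theta}, all $f\in\F$ satisfy
\begin{equation}\label{eq:positive}
\Theta_f\geq(n+1)\cdot\lambda(J_f)\cdot\eta_f\geq0 .
\end{equation}
The first claim follows because $\F$ is compact.

The integral in the second claim is a continuous function on the compact set $\{f\in\F\mid J_f(0)\leq1/2\}$, so it suffices to show that it is positive. Let $f$ be in this set. Then $f$ is not an automorphism.

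We first check that the open set $W:=B(0,1)\cap\{J_f<1/2\}$ is non-empty. This is clear if $J_f(0)<1/2$. If $J_f(0)=1/2$, then \eqref{eq:logJ} and Lemma~\ref{lem:leaf} give
\[
\Delta\log J_f(0)=-(n+1)\cdot s_1(\eta_f)(0)<0 .
\]
So $0$ is not a local minimum of~$J_f$, and again $W\neq\emptyset$.

By Proposition~\ref{prop:rankone}, the real analytic function $s_2(\eta_f)$ does not vanish identically on~$\B$. Hence, $\eta_f$ has rank at least two at some point of~$W$. There $\lambda(J_f)>0$, so \eqref{eq:positive} shows that $s_2(\Theta_f)>0$ at this point. As $s_2(\Theta_f)\geq0$ everywhere, the integral is positive.
\end{proof}

\subsection{Pinched domains}

We transfer Lemma~\ref{lem:model} to pinched manifolds by a standard convergence argument. This step is not needed if the domain is complex hyperbolic.

\begin{lemma}\label{lem:convergence}
Let $Y_k$ be simply connected $\epsilon_k$-pinched K\"ahler manifolds with $\epsilon_k\to0$, let $y_k\in Y_k$, and let $f_k\colon Y_k\to\B$ be holomorphic with $f_k(y_k)=0$. After passing to a subsequence, there are $f\in\F$, an exhaustion of~$\B$ by open sets~$U_k$, and $C^2$-embeddings $\psi_k\colon U_k\to Y_k$ such that:
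\begin{enumerate}
\item $\psi_k(0)=y_k$ and $B(y_k,2)\subset\psi_k(U_k)$;
\item the pulled back metrics and complex structures converge to those of~$\B$ in $C^1$ on compact sets;
\item $f_k\circ\psi_k\to f$ in $C^2$ on compact sets.
\end{enumerate}
\end{lemma}

\begin{proof}
By Remark~\ref{rem:pinched}, we may assume that the $Y_k$ are Hadamard manifolds of uniformly bounded curvature. The Cheeger--Gromov compactness theorem~\cite[Chapter~11]{petersen} gives a subsequence that converges in the pointed $C^{1,\alpha}$-topology, for some $\alpha\in(0,1)$, to a complete manifold $(Y,g,y)$. Let $\psi_k$ be the corresponding embeddings. The limit is simply connected, because all metric balls in the~$Y_k$ are contractible.

The complex structures are parallel, so their pull-backs are locally bounded in~$C^{1,\alpha}$. A subsequence converges in~$C^1$ to a parallel orthogonal complex structure on~$Y$. The Christoffel symbols converge locally uniformly, so the curvature tensors converge as distributions. By Remark~\ref{rem:pinched}, the curvature of~$g$ is the tensor of constant holomorphic sectional curvature~$-4$. In particular, $g$ is a weak solution of the Einstein equation, and thus smooth in harmonic coordinates~\cite{anderson}. Hence, $(Y,y)$ is holomorphically isometric to $(\B,0)$~\cite[Chapter~IX.7]{kn}.

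The components of $f_k\circ\psi_k$ are bounded by~$1$ and harmonic for the pulled back metrics. By the Schauder estimates, they are locally bounded in~$C^{2,\alpha}$. So a subsequence converges in~$C^2$ on compact sets. The limit~$f$ is holomorphic with $|f|\leq1$ and $f(0)=0$. By the maximum principle, $f\in\F$.
\end{proof}

\begin{prop}[local estimate]\label{prop:local}
Let $A$ and $\kappa$ be as in Lemma~\ref{lem:model}. For every $\gamma\in(0,1]$ there is an $\vare\in(0,\vare_0]$ such that the following holds for all simply connected $\vare$-pinched K\"ahler manifolds~$Y$, all holomorphic maps $f\colon Y\to\B$, and all $y\in Y$:
\begin{enumerate}
\item $\|d_yf\|\leq1+\gamma$, and the eigenvalues of $\Theta_f$ at~$y$ lie in $[-\gamma,A]$;
\item if $J_f(y)\leq1/2$, then $\int_{B(y,1)}s_2(\Theta_f)\geq\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Otherwise, there are counterexamples $(Y_k,f_k,y_k)$ with pinching constants tending to~$0$, all of which violate the same assertion. Composing with automorphisms of~$\B$, we may assume that $f_k(y_k)=0$. We apply Lemma~\ref{lem:convergence} and obtain a limit $f\in\F$.

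On compact sets, $J_{f_k}\circ\psi_k\to J_f$ in~$C^1$. By~\eqref{eq:theta-eta} and Remark~\ref{rem:pinched}, we have $\psi_k^*\theta_{f_k}\to\theta_f$ locally uniformly. So \eqref{eq:Theta} shows that $\psi_k^*\Theta_{f_k}\to\Theta_f$ locally uniformly. Therefore, the norm of $d_{y_k}f_k$, the number $J_{f_k}(y_k)$, the eigenvalues of $\Theta_{f_k}$ at~$y_k$, and the integral of $s_2(\Theta_{f_k})$ over $B(y_k,1)$ converge to the corresponding quantities for~$f$ at~$0$. Since $\|d_0f\|\leq1$, Lemma~\ref{lem:model} gives a contradiction for large~$k$.
\end{proof}

\subsection{Conclusion of the proof}

We put
\[
\delta_n:=\frac{\kappa}{4n^2A^2V}\in(0,1)
\]
and choose $\gamma\in(0,1]$ so small that
\begin{equation}\label{eq:gamma}
\binom n2 A\gamma\leq\frac\kappa{2V}
\qquad\text{and}\qquad
(1+\gamma)^{2n}\leq1+\delta_n .
\end{equation}
Let $\vare_n<1$ be a constant provided by Proposition~\ref{prop:local} for this~$\gamma$. All these numbers depend only on~$n$.

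Let $M$ and $f$ be as in Theorem~\ref{thm:holo}, where $f$ is not a biholomorphism. We set
\[
Z:=\{x\in M\mid J_f(x)\leq1/2\}.
\]

\begin{lemma}\label{lem:nonempty}
We have $\vol(Z)>0$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is empty. Then $J_f>1/2$ and $\|df\|\leq2$ everywhere, so the singular values of~$df$ are bounded away from zero. Hence, the metric on~$\widetilde M$ pulled back from~$\B$ is complete, and $f$ is a covering map. As $\B$ is simply connected, $f$ is a biholomorphism, which we excluded.

So $Z\neq\emptyset$. By Proposition~\ref{prop:local}(2), the form $\Theta_f$ is non-zero on a non-empty open subset of~$M$. This subset lies in~$Z$ by Lemma~\ref{lem:Theta}.
\end{proof}

\begin{lemma}\label{lem:lower}
We have
\[
\int_M s_2(\Theta_f)\geq\frac\kappa{2V}\cdot\vol(Z).
\]
\end{lemma}

\begin{proof}
We write $s_2(\Theta_f)=u_+-u_-$ as the difference of its positive and negative parts. For $x,y\in M$, let $m(x,y)$ be the number of lifts of~$y$ in the ball $B(\tilde x,1)\subset\widetilde M$, where $\tilde x$ is any lift of~$x$. This function is symmetric, and $\int_M m(x,y)\,dx=\vol B(\tilde y,1)\leq V$. By Proposition~\ref{prop:local}(2), all $x\in Z$ satisfy
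\[
\kappa\leq\int_{B(\tilde x,1)}u_+=\int_M m(x,y)\,u_+(y)\,dy .
\]
Integrating over $x\in Z$ gives $\kappa\cdot\vol(Z)\leq V\int_Mu_+$.

By Proposition~\ref{prop:local}(1), each product of two eigenvalues of~$\Theta_f$ is at least~$-A\gamma$. So \eqref{eq:gamma} gives $u_-\leq\kappa/(2V)$. Moreover, $u_-$ vanishes outside~$Z$. Subtracting the two estimates proves the claim.
\end{proof}

The form $\Theta_f$ is bounded and closed, it vanishes outside~$Z$, and it satisfies $|s_1(\Theta_f)|\leq nA$. Lemmas~\ref{lem:lower} and~\ref{lem:hodge} yield
\[
\frac\kappa{2V}\cdot\vol(Z)\leq\int_Ms_2(\Theta_f)\leq\frac{n^2A^2\cdot\vol(Z)^2}{2\vol(M)} .
\]
By Lemma~\ref{lem:nonempty}, we may divide by $\vol(Z)$ and obtain
\[
\vol(Z)\geq4\delta_n\cdot\vol(M).
\]
Finally, $J_f\leq\|df\|^{2n}\leq1+\delta_n$ everywhere and $J_f\leq1/2$ on~$Z$. Thus,
\[
\int_MJ_f\leq(1+\delta_n)\cdot\vol(M)-\frac12\vol(Z)\leq(1-\delta_n)\cdot\vol(M).
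\]
This proves Theorem~\ref{thm:holo}.\qed

\section{Volumes of representations and mapping degrees}\label{sec:degrees}

From now on, $\vare_n$ and $\delta_n$ are the constants of Theorem~\ref{thm:holo}, and $c_n:=1-\delta_n$.

\subsection{Representations}

We use Corlette's existence theorem for equivariant harmonic maps and the equivariant form of Siu's complex analyticity theorem.

\begin{thm}[{\cite{corlette,siu}}]\label{thm:harmonic}
Let $M$ be a closed K\"ahler manifold, let $n\geq2$, and let $\rho\colon\pi_1(M)\to\PU(n,1)$ be a representation without a fixed point in~$\partial\B$. Then there is a $\rho$-equivariant harmonic map $\widetilde M\to\B$. If its differential has real rank at least~$4$ at some point, then this map is holomorphic or anti-holomorphic.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Suppose that $\rho$ fixes a point $p\in\partial\B$. The function
\[
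b(z)=\log\frac{|1-\langle z,p\rangle|^2}{1-|z|^2}
\]
is a multiple of a Busemann function at~$p$, so the stabilizer of~$p$ changes it only by additive constants. Hence, $i\bar\partial b$ is a $\rho$-invariant primitive of~$\omega_\B$. By Stokes' theorem, $\vol(\rho)=0$, contrary to the hypothesis.

So Theorem~\ref{thm:harmonic} provides a $\rho$-equivariant harmonic map $f\colon\widetilde M\to\B$. Since $\vol(\rho)\neq0$, it has real rank $2n\geq4$ somewhere, and thus it is holomorphic or anti-holomorphic. In the second case, we replace $f$ and $\rho$ by their complex conjugates, which does not change $|\vol(\rho)|$. So we may assume that $f$ is holomorphic. Then
\[
\int_MJ_f=|\vol(\rho)|>(1-\delta_n)\cdot\vol(M).
\]
By Theorem~\ref{thm:holo}, the map $f$ is a biholomorphism. It conjugates the deck action of $\pi_1(M)$ to~$\rho$, and all claims follow.
\end{proof}

\subsection{Complex hyperbolic manifolds}

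\begin{lemma}\label{lem:mostow}
Let $\dim X\geq3$ and let $\varphi\colon M\to N$ be a map of non-zero degree between $X$-manifolds. If $\varphi_*$ is injective on a finite index subgroup of $\pi_1(M)$, then $\varphi$ is homotopic to a Riemannian covering.
\end{lemma}

\begin{proof}
The kernel of~$\varphi_*$ is finite, and hence trivial because $\pi_1(M)$ is torsion-free. The image has finite index because $\deg\varphi\neq0$. So $\varphi$ lifts to a homotopy equivalence from~$M$ to a finite covering of~$N$. By Mostow rigidity~\cite{mostow73}, this lift is homotopic to an isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Suppose that $\eff(\varphi)>c_n$. Let $\Gamma'\subset\pi_1(M)$ be the finite index subgroup of all~$g$ such that both $g$ and $\varphi_*(g)$ act holomorphically on~$\B$. Then $M':=\Gamma'\backslash\B$ is a closed $0$-pinched K\"ahler manifold. The representation $\rho:=\varphi_*|_{\Gamma'}$ takes values in $\PU(n,1)$ and satisfies
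\[
|\vol(\rho)|=[\pi_1(M):\Gamma']\cdot|\deg\varphi|\cdot\vol(N)=\eff(\varphi)\cdot\vol(M').
\]
By Theorem~\ref{thm:rep}, it is injective. Now Lemma~\ref{lem:mostow} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:virtual}]
If a finite covering~$M'$ of~$M$ maps to~$N$ with efficiency greater than~$c_n$, then $M'$ is also a Riemannian covering of~$N$ by Theorem~\ref{thm:degree}.
\end{proof}

\subsection{The other symmetric spaces}

The remaining cases of Corollary~\ref{cor:classification} follow from classical results, and we claim no novelty for them.

\begin{prop}[folding]\label{prop:fold}
For all $d\geq2$ and $k\geq1$, there is a map of efficiency $k/(k+2)$ between oriented closed connected real hyperbolic $d$-manifolds. It is not homotopic to a covering.
\end{prop}

\begin{proof}
There is an oriented closed hyperbolic $d$-manifold~$N$ that contains an embedded, connected, two-sided, non-separating, totally geodesic hypersurface~\cite{millson}. Cutting along it gives a connected manifold~$P$ with two boundary components $\Sigma_-$ and~$\Sigma_+$.

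We take copies $P_0,\dots,P_k$ of~$P$ and a copy $\overline P$ with the opposite orientation. For $0\leq j<k$, we glue $\Sigma_+\subset P_j$ to $\Sigma_-\subset P_{j+1}$ as in~$N$. We then glue $\Sigma_+\subset P_k$ to $\Sigma_+\subset\overline P$ and $\Sigma_-\subset\overline P$ to $\Sigma_-\subset P_0$ by the identity. The result is an oriented closed hyperbolic manifold~$M$ of volume $(k+2)\vol(N)$. The projections of the pieces to~$N$ fit together to a map $M\to N$ of degree $(k+1)-1=k$. Hyperbolic volume is a homotopy invariant~\cite[Chapter~6]{thurston}, so a map homotopic to a covering would have efficiency~$1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
If $X$ is a real hyperbolic space, then Proposition~\ref{prop:fold} shows that there is no such constant. If $X$ is a complex hyperbolic space of complex dimension $n\geq2$, then $c_n$ has the required property by Theorem~\ref{thm:degree}.

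In all other cases, $X$ has higher rank, or is a quaternionic hyperbolic space of quaternionic dimension at least~$2$, or is the Cayley hyperbolic plane. Let $G$ be the identity component of its isometry group. By superrigidity~\cite{margulis,corlette92}, every homomorphism from a cocompact lattice of~$G$ to~$G$ with Zariski dense image extends to a continuous endomorphism of~$G$.

Let $\varphi\colon M\to N$ be a map of non-zero degree between $X$-manifolds. Let $\Gamma'\subset\pi_1(M)$ be the finite index subgroup of all $g\in\pi_1(M)\cap G$ with $\varphi_*(g)\in G$. Then $\varphi_*(\Gamma')$ has finite index in $\pi_1(N)$, and so it is Zariski dense by the Borel density theorem. The extension of $\varphi_*|_{\Gamma'}$ is a non-trivial endomorphism of the simple group~$G$, and hence injective. By Lemma~\ref{lem:mostow}, the map $\varphi$ is homotopic to a covering. So $c=0$ has the required property.
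\end{proof}

\end{document}
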